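\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Qpbar}{\overline{\Q}_p}
\newcommand{\Zpbar}{\overline{\Z}_p}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\huaS}{\mathfrak{S}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\diag}{\operatorname{diag}}

\title{Uniform Potential Diagonalizability of Crystalline Representations}
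\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K/\Q_p$ be a finite extension with ramification index $e$. We show that all $d$-dimensional crystalline representations of $G_K$ with Hodge-Tate weights in $\{0,\ldots,h\}$ become diagonalizable over one explicit extension, whose degree is bounded in terms of $d$, $h$ and $e$, independently of $p$. For large $p$ this extension is tame, and for $d=e=2$ its ramification index is optimal.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a finite extension of $\Q_p$, with absolute Galois group $G_K$ and ramification index $e$. The automorphy lifting theorems of \cite{BLGGT} require the local representations above $p$ to be \emph{potentially diagonalizable}: over some finite extension $L/K$, they must lie on the same component of a crystalline deformation space as a sum of characters. One would like to know when such an $L$ exists, and how large it has to be.

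For $K$ unramified, $L$ exists for crystalline representations with weights in $\{0,\ldots,p-2\}$ by \cite{BLGGT}, and Gao and Liu \cite{GL} extended the range to $\{0,\ldots,p-1\}$. Under a cyclotomic-freeness hypothesis, Bartlett reached $\{0,\ldots,p\}$ in \cite{Bar1} and treated pseudo-Barsotti-Tate weights over ramified fields in \cite{Bar2}. For arbitrary $K$, the two-dimensional potentially Barsotti-Tate case is in \cite{GK}. Bartlett, Le Hung and Levin \cite{BLL} recently settled dimension three with weights $(2,1,0)$ for $p\geq5$.

In this paper we show that $L$ always exists, and that its degree can be bounded \emph{independently of $p$}. Consider crystalline representations of dimension $d$ with weights in $\{0,\ldots,h\}$, and put $m=\lcm(1,\ldots,h)^{d-1}$. If $p$ is large in terms of $d,h,e$, it suffices to adjoin an $m$-th root of a uniformizer to the unramified extension of degree $\lcm(1,\ldots,d)$. So no wild ramification is needed. For regular weights, ``large'' means $p\geq(3h+2)em$. For $d=e=2$, no smaller ramification index works. For the finitely many remaining primes we adjoin in addition a root of an explicit trinomial. The precise statement is Theorem \ref{main}. We do not know whether a tame extension suffices for every $p$.

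The proof rests on Proposition \ref{family}, which corrects a nearly crystalline family of Kisin modules to a crystalline one. For large $p$ we apply it over a ball in a product of flag varieties, and a graded Noether normalization shows that this ball is connected. The degeneration of flag varieties used here, and the dimension count in Lemma \ref{good}, are those of \cite{Bar3}. The idea of exploiting a contracting torus action comes from \cite{LLHLM}. For small $p$ we first connect Kisin modules with no crystalline condition, using the factorizations behind the splitting models of \cite{PR}. The trinomial then makes the whole path nearly crystalline. This last step is suggested by Colmez's proof that $\Qpbar$ is dense in $B_{\mathrm{dR}}^+$ \cite{Col}.

\section*{Notations}

We fix $d,h\geq1$ and normalize $|p|=p^{-1}$. Let $k$ be the residue field of $K$ and $K_0=W(k)[1/p]$. Let $\pi$ be a uniformizer, $P(u)$ its minimal polynomial over $K_0$, and $r=|\pi|$. We fix compatible $p$-power roots of $\pi$. They define a subgroup $G_\infty\subset G_K$ and an embedding $W(k)[[u]]\subset\Ainf=W(\bigO_{\mathbb C_p}^\flat)$.

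The coefficient field $E/\Q_p$ is finite, with integers $\bigO$, uniformizer $\varpi$ and residue field $\F$. We enlarge it freely. The letters $\sigma$ and $\tau$ denote embeddings of $K_0$ and of $K$ into $E$. We put $\pi_\tau=\tau(\pi)$, and $w=u-\pi_\tau$ when $\tau$ is understood. The cyclotomic character has Hodge-Tate weight $1$. A Hodge type is a tuple $\mu=(\mu_\tau)$ with $0\leq\mu_{\tau,1}\leq\cdots\leq\mu_{\tau,d}\leq h$. It is \emph{regular} if each $\mu_\tau$ has distinct entries. We write $x^\lambda=\diag(x^{\lambda_1},\ldots,x^{\lambda_d})$.

Throughout, $S$ is a reduced, geometrically connected $E$-affinoid algebra with its spectral norm, and $S^\circ$ is its unit ball. Points of $S$ are $\Qpbar$-valued. Put
$$\huaS_S=W(k)[[u]]\otimes_{\Z_p}S^\circ\subset\textstyle\prod_\sigma S^\circ[[u]].$$
The $S$-linear Frobenius $\varphi$ permutes the factors and sends $u$ to $u^p$. When working at $\tau$ we use the factor $\sigma=\tau|_{K_0}$. For a power series $F=\sum F_iu^i$ put $|F|_\varrho=\sup_i|F_i|\varrho^i$ and $|F|=|F|_r$. For tuples and matrices we take the maximum over the entries.

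\section{Definitions and Preliminaries}

\subsection{Potential Diagonalizability}

We follow \cite{BLGGT} \S1.4. Let $\rho_1,\rho_2:G_K\to\GL_d(\Zpbar)$ be crystalline, with equivalent reductions and the same Hodge type. We write $\rho_1\sim\rho_2$ if they lie on a common irreducible component of the geometric generic fibre of the crystalline lifting ring. This generic fibre is regular \cite{Kis08}, so $\sim$ is an equivalence relation. It is compatible with $\GL_d(\Zpbar)$-conjugation and with twisting by crystalline characters.

We call $\rho_1$ \emph{diagonalizable} if it is related by $\sim$ to a sum of crystalline characters. A $\Qpbar$-representation is called diagonalizable if one of its stable lattices is, and \emph{potentially diagonalizable} if this holds over a finite extension. The latter property is independent of the lattice, by Lemma 1.4.1 of \cite{BLGGT}.

\begin{lemma}\label{connect}
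Let $\rho_S:G_K\to\GL_d(S^\circ)$ be continuous. Suppose that $\rho_S\bmod\varpi$ takes values in $\GL_d(\F)$, and that all fibres $\rho_s$ are crystalline of type $\mu$. Then $\rho_s\sim\rho_{s'}$ for all points $s,s'$.
\end{lemma}

\begin{proof}
We get a map from the universal lifting ring to $S^\circ$. It factors through the crystalline quotient, because it does so at every point and $S$ is reduced. Since $S$ is geometrically connected, all points land in one connected component of the geometric generic fibre. By regularity this component is irreducible.
\end{proof}

\subsection{Kisin Matrices and Frames}

A \emph{Kisin matrix} over $S$ is an $A\in M_d(\huaS_S)$ such that $P^hA^{-1}$ has entries in $\prod_\sigma S^\circ[[u]]$. It defines a Kisin module with a column of basis vectors $\mathbf e$ and $\varphi(\mathbf e)=A\mathbf e$, and it satisfies
\begin{equation}\label{bounded}
|A|_1\leq1,\qquad|A^{-1}|_{r^p}\leq p^h.
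\end{equation}
We call $A$ \emph{residually diagonal} if $A\bmod\varpi$ is diagonal with entries in $k[[u]]\otimes_{\F_p}\F$. In particular its reduction is then constant on $S$. Put $\Phi_i=\varphi^i(A)(0)$ and
$$Y_A=\lim_{i\to\infty}Y_i,\qquad Y_i=\Phi_1^{-1}\cdots\Phi_i^{-1}\varphi^i(A)\cdots\varphi(A).$$

\begin{lemma}\label{Y}
Let $A$ and $A'$ satisfy \eqref{bounded}.
\begin{enumerate}
\item $Y_A$ converges on the open unit disc, and $|Y_A^{\pm1}-1|\leq\max_{i\geq1}p^{ih-p^i/e}$.
\item If $A\equiv A'\bmod u^{e(h+1)}$, then $|Y_A^{-1}Y_{A'}-1|\leq p^{-1}|A-A'|$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have
\begin{align*}
Y_i-Y_{i-1}&=\Phi_1^{-1}\cdots\Phi_i^{-1}\,(\varphi^i(A)-\Phi_i)\,\varphi^{i-1}(A)\cdots\varphi(A),\\
Y_i^{-1}-Y_{i-1}^{-1}&=\varphi(A)^{-1}\cdots\varphi^i(A)^{-1}\,(\Phi_i-\varphi^i(A))\,\Phi_{i-1}\cdots\Phi_1,
\end{align*}
and $|\varphi^i(A)-\Phi_i|_\varrho\leq\varrho^{p^i}$ for $\varrho<1$. This gives (1). In (2),
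$$Y_A^{-1}Y_{A'}-1=\sum_{i\geq1}\varphi(A)^{-1}\cdots\varphi^i(A)^{-1}\,\varphi^i(A'-A)\,\varphi^{i-1}(A')\cdots\varphi(A').$$
The $i$-th term has norm at most $p^{ih-(h+1)(p^i-1)}|A-A'|\leq p^{-1}|A-A'|$.
\end{proof}

Fix $\mu$. Let $X$ be a matrix of power series over $\Qpbar$ converging on $|u|\leq r$. A \emph{frame} of $X$ at $\tau$ is a $G\in\GL_d(\Qpbar[[w]])$ with
$$X\in G\,w^{\mu_\tau}\,\GL_d(\Qpbar[[w]]).$$
The other frames are the $G\gamma$, where $\gamma$ is invertible and $w^{\mu_{\tau,i}-\mu_{\tau,j}}$ divides $\gamma_{ij}$ for $i>j$. So being a frame depends only on $G\bmod w^h$.

A Kisin matrix $A$ over $E$ is \emph{crystalline} if $Y_AA$ has a constant frame $G_\tau$ at every $\tau$. For constant invertible $G=(G_\tau)$, let $D(A(0),G)$ be the following filtered $\varphi$-module. It has a $K_0\otimes E$-basis $\mathbf d$ with $\varphi(\mathbf d)=\Phi_1\mathbf d$. Its $\Fil^i$ at $\tau$ is spanned by the entries of $G_\tau^{-1}\mathbf d$ whose index $j$ has $\mu_{\tau,j}\geq i$. Finally put
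$$T(A)=\{x\in(\Ainf\otimes_{\Z_p}\bigO)^d:\varphi(x)=Ax\}.$$
We use the results of \cite{Kis06} in the following form.

\begin{thm}[Kisin]\label{kisin}
\begin{enumerate}
\item Let $A$ be crystalline with constant frames $G$. Then $D=D(A(0),G)$ is admissible. The map $x\mapsto Y_A\varphi(x)$ identifies $T(A)[1/p]$, $G_\infty$-equivariantly, with the crystalline representation
$$V(A)=\mathrm{Hom}_{K_0\otimes E,\varphi,\Fil}(D,B_{\cris}^+\otimes E),$$
where a homomorphism is recorded by its value on $\mathbf d$.
\item Every $G_\infty$-stable $\bigO$-lattice in a crystalline representation of type $\mu$ arises in this way as $T(A)\subset V(A)$.
\end{enumerate}
\end{thm}

\begin{proof}
Under $\mathbf d=Y_AA\mathbf e$, the frame condition says that the Kisin module agrees with the module $\mathcal M(D)$ of \cite{Kis06} \S1.2 on $|u|\leq r$. By Frobenius they then agree on the open unit disc. So (1) follows from Theorem 1.3.8 and Proposition 2.1.5 of \cite{Kis06}, and (2) follows from Corollary 1.3.15 and Lemma 2.1.15 of \cite{Kis06}. The modules in (2) are free over each factor $\bigO[[u]]$ because they have depth two.
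\end{proof}

\subsection{Nearly Crystalline Families}

Put $\epsilon=p^{-2h-2}$. In the variable $u/\pi_\tau$, the polynomial $P/p$ is integral, and its leading and constant coefficients are units. So a series $F$ converging on $|u|\leq r$ is congruent modulo $P^h$ to a unique polynomial $\langle F\rangle$ which is divisible by $u^{e(h+1)}$ and has degree less than $e(2h+1)$. Moreover $|\langle F\rangle|\leq|F|$. In particular, $|F|\leq\epsilon$ implies $\langle F\rangle\in p\huaS_S$.

\begin{prop}\label{family}
Let $A$ be a residually diagonal Kisin matrix over $S$. Let $\eta$ and $H$ be matrices of power series over $K_0\otimes S$ converging on $|u|\leq r$. Suppose that:
\begin{enumerate}
\item $|\eta|\leq\epsilon$, and $Y_A(1+\eta)A$ has constant frames $G(s)$ at each point $s$;
\item $|H^{-1}Y_A-1|\leq\epsilon$;
\item either $H=1$, or $H$ is a series in $u^{p^N}$ with $|H^{\pm1}|\leq p^b$, for integers $b\geq0$ and $N\geq2b+6h+4$.
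\end{enumerate}
Then there is a $\rho_S$ as in Lemma \ref{connect} with $D_\cris(\rho_s^*)\simeq D(A_s(0),G(s))$. Up to $\GL_d(\Zpbar)$-conjugacy, $\rho_s$ depends only on $(A_s,\eta_s)$. It is a sum of characters if $A_s$ and $\eta_s$ are diagonal.
\end{prop}

\begin{proof}
We first make $A$ crystalline. Consider the complete set of matrices $X$ with $X=\langle X\rangle$ and $|X|\leq\epsilon$. For such $X$, the Kisin matrix $(1+X)A$ is congruent to $A$ modulo $pu^{e(h+1)}$. Put $Z(X)=Y_A^{-1}Y_{(1+X)A}$. Lemma \ref{Y} (2) gives $|Z(X)-1|\leq\epsilon$ and $|Z(X)-Z(X')|\leq p^{-1}|X-X'|$. So
$$X\longmapsto\big\langle\eta-(Z(X)-1)(1+X)\big\rangle$$
is a contraction. Let $X$ be its fixed point, $A'=(1+X)A$ and $Y=Y_{A'}$. Then $Y(1+X)\equiv Y_A(1+\eta)\bmod P^h$. Hence $A'_s$ is crystalline with frames $G(s)$, and $A'(0)=A(0)$. The matrix $A'_s$ depends only on $(A_s,\eta_s)$, and it is diagonal if they are. It remains to show that the lattices $T(A'_s)$ are $G_K$-stable and form a family with constant reduction.

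Put $\kappa=2h+1$ and $\bB=(\Ainf/P^\kappa)\widehat\otimes_{\Z_p}S^\circ$, with $p$-adic completion. A series $F$ converging on $|u|\leq r$ with $|F|\leq p^j$, $j\in\Z$, maps into $p^{-j-\kappa}\bB$. We claim that
\begin{equation}\label{invariant}
Y^{-1}g(Y)\in1+pM_d(\bB)\qquad\text{for all }g\in G_K.
\end{equation}
Since $|H^{-1}Y-1|\leq\epsilon$, we have $H^{-1}Y\in1+pM_d(\bB)$. So it suffices to prove \eqref{invariant} with $H$ in place of $Y$, and we may assume $H\neq1$. We have $g(u)=\xi u$ with $\xi\in1+P\Ainf$. By the binomial theorem, $\xi^{jp^N}-1\in p^{N-\kappa}\bB$ for all $j\geq0$. Thus $H^{-1}(g(H)-H)\in p^{N-3\kappa-2b}M_d(\bB)$, and $N-3\kappa-2b\geq1$.

Let $\beta_i$ be the $i$-th diagonal entry of $A\bmod\varpi$. It divides $u^{eh}$. As $\mathbb C_p^\flat$ is algebraically closed, the map $x\mapsto\varphi(x)-\beta_ix$ on $\bigO_{\mathbb C_p}^\flat\otimes_{\F_p}\F$ is surjective and kills some $x_i\neq0$. By successive approximation, $\diag(x_i)$ lifts to a matrix $Q$ over $\Ainf\widehat\otimes S^\circ$ with $\varphi(Q)=A'Q$.

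Since $\varphi(x_i)$ divides $u^{eh}x_i$, some coordinate of $\varphi(x_i)$ has $u$-adic valuation at most $ehp/(p-1)<e\kappa$. Therefore the map
$$M_d(S^\circ)\to M_d(\bB),\qquad R\mapsto\varphi(Q)R,$$
is, modulo $\varpi$, the base change of an injective $\F$-linear map. It follows that it has a continuous $S^\circ$-linear left inverse $\psi$ whose reduction is defined over $\F$. Indeed, lift an $\F$-linear left inverse, and correct the lift by an automorphism congruent to $1$. Now define
$$\rho_S(g)=\psi\big(Y^{-1}g(Y)\,g(\varphi(Q))\big).$$
This is continuous in $g$. By \eqref{invariant} it lies in $M_d(S^\circ)$, with reduction in $M_d(\F)$.

At a point $s$ the columns of $Q_s$ are residually independent, so they form a basis of $T(A'_s)$. By Theorem \ref{kisin}, the matrix $\rho_s(g)$ of $g$ on $V(A'_s)$ in this basis satisfies $g(Y_s\varphi(Q_s))=Y_s\varphi(Q_s)\rho_s(g)$. Hence $\rho_S(g)$ specializes to $\rho_s(g)$. As $S$ is reduced, $\rho_S$ is a representation, and it has the stated properties.
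\end{proof}

\subsection{A Normal Form}

For $1\leq j\leq h$ put $n_{\tau,j}=\#\{i:\mu_{\tau,i}\geq j\}$. For each $\sigma$, order the pairs $(\tau,j)$ with $\tau|\sigma$ lexicographically.

\begin{lemma}\label{factor}
Let $A$ be a Kisin matrix over $E$ which has a frame at every $\tau$ and is upper triangular modulo $\varpi$. Then
\begin{equation}\label{product}
A_\sigma=\Big(\prod_{(\tau,j)}g_{\tau,j}\,(u-\pi_\tau)^{\lambda_{\tau,j}}\Big)U_\sigma.
\end{equation}
Here $\lambda_{\tau,j}\in\{0,1\}^d$ has $n_{\tau,j}$ nonzero entries, $g_{\tau,j}\in\GL_d(\bigO)$ is upper unipotent modulo $\varpi$, and $U_\sigma\in\GL_d(\bigO[[u]])$ is upper triangular modulo $\varpi$.
\end{lemma}

\begin{proof}
The row vectors killed by $A_\sigma(\pi_\tau)$ form a direct summand of $\bigO^d$ of rank $n_{\tau,1}$. Put its reduction in echelon form, and let $\lambda$ mark the pivots. We obtain $g\in\GL_d(\bigO)$, upper unipotent modulo $\varpi$, such that the rows of $g^{-1}$ marked by $\lambda$ span this summand. Then $(u-\pi_\tau)^{-\lambda}g^{-1}A_\sigma$ is integral and upper triangular modulo $\varpi$. Each of its positive elementary divisors at $\pi_\tau$ has dropped by one, and those at the other roots are unchanged. Repeating this, we end with a matrix whose determinant is a unit.
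\end{proof}

The vector $\nu_\sigma=\sum_{\tau,j}\lambda_{\tau,j}$ lists the valuations of the diagonal entries of $A_\sigma\bmod\varpi$. We say that a crystalline $A$ is in \emph{normal form} if it has a factorization \eqref{product} such that:
\begin{itemize}
\item $g_{\tau,j}\equiv1$ and $U_\sigma$ is diagonal modulo $\varpi$;
\item $\nu_\sigma=\sum_{\tau|\sigma}\mu'_\tau$, where each $\mu'_\tau$ is a rearrangement of $\mu_\tau$.
\end{itemize}
In that case we write $U(z)$ for the matrix obtained from $U$ by multiplying its off-diagonal entries by $z$.

Let $m=\lcm(1,\ldots,h)^{d-1}$. Let $K'/K$ be unramified of degree $\lcm(1,\ldots,d)$, and put $K_1=K'(\pi^{1/m})$, with uniformizer $\pi^{1/m}$.

\begin{prop}\label{normal}
If $\rho$ is crystalline of type $\mu$, then $\rho|_{G_{K_1}}\simeq V(A)$ for some $A$ in normal form.
\end{prop}

\begin{proof}
An irreducible $\overline\F_p$-representation of $G_K$ of dimension $j$ is induced from a character of the unramified extension of degree $j$. So over $K'$, the reduction of a stable lattice is a successive extension of characters. By Fontaine's equivalence, the reduction of its Kisin module has a $\varphi$-stable full flag after inverting $u$. Saturating this flag, we get a crystalline Kisin matrix $A^0$ for $\rho|_{G_{K'}}$ which is upper triangular modulo $\varpi$.

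Factor $A^0$ as in Lemma \ref{factor}, and put $\nu^0_\tau=\sum_j\lambda_{\tau,j}$. Any $i$ entries of $\nu^0_\tau$ have sum at most $\sum_j\min(i,n_{\tau,j})$, so $\nu^0_\tau$ is majorized by $\mu_\tau$. By \cite{HLP} \S2.19, it is reached from a rearrangement of $\mu_\tau$ by at most $d-1$ transfers between two coordinates, each of which brings one more coordinate to its final value. All intermediate vectors are integral. A transfer replaces a vector by a convex combination of itself and its image under a transposition, with denominator at most $h$. Hence $m\nu^0_\tau$ is a sum of $m$ rearrangements of $\mu_\tau$.

The matrix $A=A^0(u^m)$ is a Kisin matrix for $K_1$, and $Y_A=Y_{A^0}(u^m)$. So $A$ is crystalline with the same frames, and $V(A)=\rho|_{G_{K_1}}$. Its vectors $\nu_\sigma=m\sum_{\tau|\sigma}\nu^0_\tau$ have the required form. Finally, factor $A$ by Lemma \ref{factor} and conjugate it by $\diag(\varpi^{-i/d})_{1\leq i\leq d}$. This makes all $g_{\tau,j}$ and $U_\sigma$ diagonal modulo $\varpi^{1/d}$.
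\end{proof}

\subsection{Tame Fields and Products of Flag Varieties}\label{tamesec}

Let $\zeta$ be a primitive $e$-th root of unity and $\Lambda=\Z[1/e,\zeta]$. Fix vectors $\mu_1,\ldots,\mu_e\in\{0,\ldots,h\}^d$, and a vector $\nu\in\{0,\ldots,eh\}^d$ whose entries have the same total sum. Let $\Fl$ be the product over $\Lambda$ of the flag varieties of types $\mu_j$, and let $n$ be its relative dimension.

A point $x=(G_j)\in\Fl(R)$ defines the submodule $M(x)\subset R[u]^d$ of vectors lying in $G_j(u-\zeta^j)^{\mu_j}R[[u-\zeta^j]]^d$ for every $j$. Let $\W\subset\Fl$ be the open locus where the $u^a\mathbf e_i$ with $0\leq a<\nu_i$ form a basis of $R[u]^d/M(x)$.

Let $\Aff$ be the affine space of polynomial matrices $C$ such that the $i$-th row of $C-u^\nu$ has degree less than $\nu_i$. For $x\in\W$, the module $M(x)$ is generated by the columns of a unique $C(x)\in\Aff$. The map $\W\to\Aff$ is finite. Indeed, $x\mapsto M(x)$ is a proper injective map to the Quot scheme of $\Lambda[u]^d/(u^e-1)^h$, and $\W$ is the preimage of an open chart of that scheme which is closed in $\Aff$.

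Let $\mathbb G_m$ act on $\Aff$ by $t\cdot C=t^\nu C(u/t)$. The coefficient of $u^a$ in row $i$ has weight $\nu_i-a>0$. For $t\neq0$, the matrix $t\cdot C(x)$ has the constant frame $t^\nu G_j$ at $t\zeta^j$. Let $\mathcal C\subset\Aff^1\times\Aff$ be the closure of the set of all $(t,t\cdot C(x))$. We call a prime $p\nmid e$ \emph{good} for $((\mu_j),\nu)$ if the fibres of $\mathcal C\cap\{t=0\}$ in characteristic $p$ have dimension at most $n$.

\begin{lemma}\label{good}
All but finitely many primes are good. If every $\mu_j$ has distinct entries, then every $p>eh$ is good.
\end{lemma}

\begin{proof}
We may assume $\W\neq\emptyset$. In characteristic zero $\mathcal C$ is irreducible of dimension $n+1$, and $t$ is nonzero on it. So the first claim follows from the constructibility of fibre dimension.

For the second claim, write $\partial=d/du$. On $\mathcal C$ we have $\det C=\prod_j\det(u-t\zeta^j)^{\mu_j}$, and both $(u^e-t^e)^hC^{-1}$ and $(u^e-t^e)C^{-1}\partial C$ are polynomial. These are closed conditions, and they hold for $t\cdot C(x)$ because its frames are constant. So a geometric point with $t=0$ is determined by the lattice which $C$ generates at $u=0$. This lattice has elementary divisors in $[0,eh]$ and is stable under $u^e\partial$.

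By column reduction, always pivoting on an entry of least valuation, the lattice is generated by a matrix $Xu^\lambda$. Here $\lambda\in\{0,\ldots,eh\}^d$, $X_{ii}=1$, and for $i\neq j$ the entry $X_{ij}$ is a polynomial of degree less than $\lambda_i-\lambda_j$. Stability says that
$$(X^{-1}\partial X)_{ij}\equiv0\bmod u^{\lambda_i-\lambda_j-e}\qquad\text{whenever }\lambda_i-\lambda_j>e.$$
The left side is $\partial X_{ij}$ plus terms involving only entries $X_{ab}$ with $\lambda_a-\lambda_b<\lambda_i-\lambda_j$. As $p>eh$, those entries determine the coefficients of $u,\ldots,u^{\lambda_i-\lambda_j-e}$ in $X_{ij}$. So each pair $\{i,j\}$ contributes at most $e$ parameters, and the total is at most $ed(d-1)/2=n$.
\end{proof}

Fix $\Lambda\to\bigO$. For $x\in\W(\Qpbar)$, let $\|x\|$ be the maximum of $1$ and the numbers $|c|^{1/\mathrm{wt}(c)}$, where $c$ runs over the coordinates of $C(x)$.

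\begin{prop}\label{ball}
Suppose that $p$ is good and $\W(\bigO)\neq\emptyset$. For every $\varrho\geq1$ in $p^{\Q}$, the smooth affinoid $\W_\varrho=\{\|x\|\leq\varrho\}$ is geometrically connected.
\end{prop}

\begin{proof}
Grade the coordinate ring $R$ of $\mathcal C_\bigO$ by the weights above, with $t$ of weight $1$. Since $p$ is good, there are homogeneous polynomials $f_1,\ldots,f_n$ on $\Aff_\bigO$, of positive weights, such that $R/(\varpi,t,f_1,\ldots,f_n)$ is finite. By the graded Nakayama lemma, $R$ is finite over $\bigO[t,f_1,\ldots,f_n]$. So each coordinate $c$ satisfies a homogeneous monic equation over this ring.

Setting $t=1$, we see that $f:\W_\bigO\to\Aff^n_\bigO$ is finite, and that
$$\|x\|=\max\big(1,|f_1(x)|^{1/\mathrm{wt}(f_1)},\ldots,|f_n(x)|^{1/\mathrm{wt}(f_n)}\big).$$
Thus $\W_\varrho$ is the full preimage of a closed polydisc, and $\W_1$ is the full preimage of the unit polydisc. On generic fibres $f$ is flat, being a finite map between smooth varieties of dimension $n$. So every connected component of $\W_\varrho$ surjects onto the polydisc, and hence meets $\W_1$.

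Now $\W_1$ is the generic fibre of the formal completion of $\W_\bigO$. The scheme $\W_\bigO$ is smooth, and its special fibre is a nonempty open subset of $\Fl_\F$. So $\W_1$ is connected, and therefore $\W_\varrho$ is connected. The same argument applies over every finite extension of $E$.
\end{proof}

Suppose now that $p\nmid e$ and $\pi^e\in K_0$. For each $\sigma$, the $\pi_\tau$ with $\tau|\sigma$ are of the form $t_\sigma\zeta^j$. So a matrix in normal form gives data $((\mu_\tau)_{\tau|\sigma},\nu_\sigma)$ and a scheme $\W^\sigma$ as above. The coordinate flags attached to the $\mu'_\tau$ give a point $x'_\sigma\in\W^\sigma(\bigO)$ with $C(x'_\sigma)$ diagonal.

\begin{prop}\label{tame}
In this setting, let $A$ be in normal form. If $p\geq(3h+2)e$ and $p$ is good for every $\sigma$, then $V(A)$ is diagonalizable.
\end{prop}

\begin{proof}
We have $p^i/e\geq i(3h+2)$ for $i\geq1$. By Lemma \ref{Y} (1), every Kisin matrix $B$ satisfies $|Y_B^{\pm1}-1|\leq\epsilon$. So if $B$ is residually diagonal and $B$ itself has constant frames at each point, then Proposition \ref{family} applies with $\eta=Y_B^{-1}-1$ and $H=1$.

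Let $G$ be constant frames of $Y_AA$, and put $B^0=(1+\langle Y_A-1\rangle)A$. Then $B^0\equiv A\bmod pu$, and $B^0$ has the frames $G$. The cokernel of $B^0_\sigma$ on $\bigO[[u]]^d$ is $\bigO$-free on the $u^a\mathbf e_i$ with $a<\nu_{\sigma,i}$, as one sees modulo $\varpi$. Hence $B^0_\sigma=C_\sigma U'_\sigma$, where $C_\sigma\in\Aff(\bigO)$ is congruent to $u^{\nu_\sigma}$, and $U'_\sigma\in\GL_d(\bigO[[u]])$ is diagonal modulo $\varpi$. Since $C_\sigma$ has constant frames, $C_\sigma=t_\sigma\cdot C(x_\sigma)$ for some $x_\sigma\in\W^\sigma(E)$. The congruence gives $\|x_\sigma\|<r^{-1}$.

Let $\varrho=\max_\sigma\|x_\sigma\|$, and let $S$ be the algebra of $\prod_\sigma\W^\sigma_\varrho\times\{|z|\leq1\}$. It is geometrically connected by Proposition \ref{ball}. Over $S$ consider
$$B_\sigma=(t_\sigma\cdot C(x))\,U'_\sigma(z),$$
where $z$ scales the off-diagonal entries of $U'_\sigma$. Since $\varrho r<1$, this matrix is integral and, after enlarging $E$, residually diagonal. It is a Kisin matrix: $P^h(t_\sigma\cdot C(x))^{-1}$ is polynomial, and it is integral because $\det(t_\sigma\cdot C(x))$ is monic and integral. It also has constant frames at every point.

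So Proposition \ref{family} gives a family $\rho_S$. Its fibre at $((x_\sigma),1)$ is a lattice in $V(A)$. Its fibre at $((x'_\sigma),0)$ is a sum of characters. Now apply Lemma \ref{connect}.
\end{proof}

\subsection{A Trinomial Extension}\label{wildsec}

Here $p$ and $K$ are arbitrary. Let $\ell$ be the least integer with $p^{\ell-1}\geq eh$, and put
$$b=h\ell,\quad a=25dhb,\quad c=60dhb,\quad N=4hc,\quad q=p^N,$$
$$y(v)=v^q+v^{qec+1}.$$
Let $L=K(\alpha)$, where $y(\alpha)=\pi$ and $|\alpha|<1$. By Weierstrass preparation, $L/K$ is totally ramified of degree $q$ with uniformizer $\alpha$, and the minimal polynomial $P_L(v)$ of $\alpha$ over $K_0$ is a unit multiple of $P(y(v))$. We use the variable $v$ for $L$, and norms of series in $v$ are taken at radius $|\alpha|$.

Lemma \ref{Y} (1) gives $|Y_A^{\pm1}|\leq p^b$ for every Kisin matrix $A$ for $K$. Define $\delta_K$ by $|\pi P'(\pi)|=p^{-1-\delta_K}$, and define $\delta_L$ in the same way. The usual bound on the different gives $\delta_K\leq v_p(e)\leq\ell-1$. The second term of $y$ dominates in $\alpha y'(\alpha)$, so $\delta_L\leq\delta_K+c$.

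Let $A$ be a Kisin matrix over $S$. A \emph{bounded framing} of $A$ is a tuple of matrices $G_\tau\in M_d(S[u])$ of degree less than $h$ such that:
\begin{itemize}
\item $G_\tau$ is a frame of $Y_AA$ at $\tau$, at every point of $S$;
\item $G_\tau$ has an inverse $G^*_\tau$ modulo $w^h$, of degree less than $h$, and $|G_\tau|_1,|G^*_\tau|_1\leq p^a$.
\end{itemize}

\begin{prop}\label{lift}
A residually diagonal $A$ with a bounded framing $G$ gives a family $\rho_S$ of representations of $G_L$ as in Lemma \ref{connect}. The fibre $\rho_s$ depends only on $A_s$, and on the $G_{\tau,s}$ up to right multiplication by constant matrices. If the $G_{\tau,s}$ are constant, then $\rho_s$ is a lattice in $V(A_s)|_{G_L}$. If moreover $A_s$ is diagonal, then $\rho_s$ is a sum of characters.
\end{prop}

\begin{proof}
We apply Proposition \ref{family} over $L$ to $B=A(y)$ and $H=Y_A(v^q)=Y_{A(v^q)}$. Condition (3) there is clear. Since $|y-v^q|\leq p^{-c}$, Lemma \ref{Y} (2) gives $|H^{-1}Y_B-1|\leq p^{-c}$, which implies (2). It remains to construct $\eta$.

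The Lagrange polynomial $l_\tau=P/((u-\pi_\tau)P'(\pi_\tau))$ has norm $p^{\delta_K}$. So
$$\iota_\tau=l_\tau^h\sum_{j<h}\binom{h-1+j}{j}(1-l_\tau)^j$$
has norm at most $p^{2h\delta_K}$. To order $h$, it equals $1$ at $\pi_\tau$ and $0$ at the other roots. For each embedding $\tau'$ of $L$, define $\iota_{\tau'}(v)$ from $P_L$ in the same way.

For $\tau'|\tau$, let $R_{\tau'}$ be the Taylor polynomial of degree less than $h$ of $G_\tau(\alpha_{\tau'}^q)-G_\tau(v^q)$ at $\alpha_{\tau'}=\tau'(\alpha)$. For $0<i<h$, the binomial coefficients $\binom{qj}{i}$ are divisible by $p^{N-h}$. Hence $|R_{\tau'}|\leq p^{a+h-N}$. In the factor $\sigma$ put
$$\Theta=\sum_{\tau|\sigma}\Big(\iota_\tau(y)\big(G_\tau(v^q)-G_\tau(y)\big)+\sum_{\tau'|\tau}\iota_{\tau'}R_{\tau'}\Big)G^*_\tau(y),$$
and define $\eta$ by $1+\eta=Y_B^{-1}(1+\Theta)Y_A(y)$. Then
$$|\Theta|\leq\max\big(p^{2h\delta_K+2a-c},\,p^{2h\delta_L+2a+h-N}\big)\leq p^{2h\delta_K+2a-c}.$$
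Also $|Y_A(y)-H|\leq p^{b+1-c}$. Therefore $|\eta|\leq p^{2b+2a+2h\delta_K+1-c}\leq\epsilon$.

By construction, $(1+\Theta)G_\tau(y)\equiv G_\tau(\alpha_{\tau'}^q)$ modulo $(v-\alpha_{\tau'})^h$. So the matrix $Y_B(1+\eta)B=(1+\Theta)\,(Y_AA)(y)$ has the constant frame $G_\tau(\alpha^q_{\tau'})$ at $\tau'$. This proves (1).

Right multiplication of $G_\tau$ by a constant matrix does not change $\Theta$, and $\Theta=0$ when the $G_\tau$ are constant. As $B(0)=A(0)$, the remaining assertions follow.
\end{proof}

\begin{prop}\label{wild}
If $A$ is in normal form, then $V(A)|_{G_L}$ is diagonalizable.
\end{prop}

\begin{proof}
\emph{Step 1: a chain of paths.} For a tuple $x=(g_{\tau,j},g'_{\tau,j},z)$ of matrices and a scalar, put
$$A(x)_\sigma=\Big(\prod_{(\tau,j)}g_{\tau,j}(u-\pi_\tau)^{\lambda_{\tau,j}}g'_{\tau,j}\Big)U_\sigma(z).$$
By a \emph{path} we mean a polynomial map $s\mapsto x(s)$ over $\bigO$ with $A(x(s))\equiv A\bmod\varpi$. Its ends are $x(0)$ and $x(1)$. A path defines a residually diagonal Kisin matrix over the closed unit disc. We claim that a chain of paths joins $A$ to the diagonal matrix $A^1$ with $A^1_\sigma=\prod_{\tau|\sigma}(u-\pi_\tau)^{\mu'_\tau}U_\sigma(0)$.

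A linear path takes us to $g=g'=1$ and $z=0$. Fix $\sigma$, and regard the $\lambda_{\tau,j}$ as the rows of an array of zeros and ones. The array whose rows are the indicator vectors of $\{i:\mu'_{\tau,i}\geq j\}$ gives $A^1$, and it has the same row and column sums. By Ryser's theorem \cite{Rys}, the two arrays are related by interchanges of $2\times2$ subarrays. Such an interchange permutes the patterns $(1,0)$ and $(0,1)$ occurring in two fixed columns. Write this permutation as a product of transpositions of neighbours in the sequence of those patterns.

It therefore suffices to swap two columns along an interval of rows on which they have the same sum. To do this, conjugate the factors in that interval by
$$\begin{pmatrix}1&s\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-s&1\end{pmatrix}\begin{pmatrix}1&s\\0&1\end{pmatrix},$$
placed in those two coordinates. Modulo $\varpi$ this matrix commutes with the product of the factors, so we get a path. At $s=1$ it performs the swap. This proves the claim.

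\emph{Step 2: moving the junctions.} The $i\times i$ minors of $w^{\lambda_{\tau,j}}$ vanish to order at least $\max(0,i+n_{\tau,j}-d)$. Summing over $j$, we see that the $i\times i$ minors of $A(x)$ are divisible by $w^{\mu_{\tau,1}+\cdots+\mu_{\tau,i}}$. Let $\Delta_{\tau,i}(x)$ be the matrix of the quotients, evaluated at $w=0$. Its entries are polynomials in $x$ over $\bigO$.

Suppose that $A(x)$ is crystalline, as $A$ and $A^1$ are. Write $Y_{A(x)}A(x)=Gw^{\mu_\tau}X$. By the Iwasawa decomposition we may take $G\in\GL_d(\bigO)$. The matrix $P^hX^{-1}=P^hA(x)^{-1}Y_{A(x)}^{-1}Gw^{\mu_\tau}$ has norm at most $p^b$. Its coefficient of $w^h$ gives
$$|X(\pi_\tau)^{-1}|\leq p^{b+h(1+\delta_K)}\leq p^{2b}.$$
Taking $i$-th exterior powers in $w^{\mu_\tau}=G^{-1}Y_{A(x)}A(x)X^{-1}$, we obtain $|\Delta_{\tau,i}(x)|\geq p^{-3db}$.

In particular each $\Delta_{\tau,i}$ has Gauss norm at least $p^{-3db}$. The Gauss norm of a polynomial is its supremum on any open residue polydisc. On a closed polydisc, finitely many polynomials attain their suprema at a common point. So we may move each inner junction of the chain, within its residue class, to a point where all $|\Delta_{\tau,i}|\geq p^{-4db}$. We adjust the paths by linear terms which vanish modulo the maximal ideal.

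\emph{Step 3: framing a path.} For each $\tau$ choose $\Gamma,\Gamma'\in\GL_d(\bigO)$ with sufficiently general reductions. Let $f_i(s,w)$ be the leading $i\times i$ minor of $\Gamma A(x(s))\Gamma'$, divided by $w^{\mu_{\tau,1}+\cdots+\mu_{\tau,i}}$. Decomposable vectors span each exterior power, so we can arrange that $|f_i(s,0)|=|\Delta_{\tau,i}(x(s))|$ for $s=0,1$ and all $i$.

Let $S$ be the algebra of the locus in $|s|\leq1$ where $|f_i(s,0)|\geq p^{-4db}$ for all $\tau$ and $i$. This locus is a closed disc with finitely many open discs removed. So it is geometrically connected, and it contains $0$ and $1$.

Gaussian elimination shows that $\Gamma A(x(s))\Gamma'$ has a lower unipotent frame $J$. By Cramer's rule, each entry of $J^{\pm1}$ below the diagonal is an integral series divided by some $f_i$. On $S[w]/w^h$ use the submultiplicative norms $\|\sum F_jw^j\|_\varrho=\max_{j<h}|F_j|\varrho^j$, and put $\theta=p^{-5db}$. Then $\|f_i^{-1}\|_\theta\leq p^{4db}$. So the frame $G_\tau=Y_{A(x(s))}\Gamma^{-1}J\bmod w^h$ satisfies
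\begin{equation}\label{size}
\|G_\tau^{\pm1}\|_\theta\leq\theta^{-1}.
\end{equation}
As $p^a=\theta^{-5h}$, this is a bounded framing. By Proposition \ref{lift} and Lemma \ref{connect}, the representations attached to the two ends of the path are related by $\sim$.

\emph{Step 4: changing the framing.} Let $G$ and $G'$ be two framings of one Kisin matrix over $E$, both satisfying \eqref{size}. At each $\tau$, put $\gamma=G^{-1}G'$ modulo $w^h$, let $\gamma_0$ be its constant term, and set
$$\gamma_s=\gamma_0+s(\gamma-\gamma_0).$$
Then $G\gamma_s$ is a frame for all $|s|\leq1$. We have $\|\gamma^{\pm1}\|_\theta\leq\theta^{-2}$, so $\|\gamma_0^{-1}(\gamma-\gamma_0)\|_{\theta^5}\leq1$. Hence $\|(G\gamma_s)^{\pm1}\|_{\theta^5}\leq\theta^{-3}$. Thus $G\gamma_s$ is a bounded framing over the unit disc, running from $G\gamma_0$ to $G'$. So $G$ and $G'$ give representations related by $\sim$.

Apply Step 4 at each junction. At the two ends of the chain, use it to pass to constant frames in $\GL_d(\bigO)$. By Proposition \ref{lift}, we have related a lattice in $V(A)|_{G_L}$ to a sum of characters.
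\end{proof}

\section{The Main Theorem and Its Proof}

\begin{thm}[\textbf{Main Theorem}]\label{main}
Let $K/\Q_p$ be finite with ramification index $e$. Let $\pi$ be a uniformizer, chosen with $\pi^e\in K_0$ if $p\nmid e$. Put $m=\lcm(1,\ldots,h)^{d-1}$ and $K_1=K'(\pi^{1/m})$, where $K'/K$ is unramified of degree $\lcm(1,\ldots,d)$. Let $\rho:G_K\to\GL_d(\Qpbar)$ be crystalline, with $\HT_\tau(\rho)\subseteq\{a_\tau,\ldots,a_\tau+h\}$ for some integers $a_\tau$.
\begin{enumerate}
\item If the weights are regular and $p\geq(3h+2)em$, then $\rho$ is diagonalizable over the tame extension $K_1$.
\item There is a $p_0=p_0(d,h,e)$ such that, for $p\geq p_0$, the same holds for arbitrary weights.
\item For every $p$, $\rho$ is diagonalizable over a totally ramified extension of $K_1$ which is independent of $\rho$ and has degree at most $(p^2emh)^{240dh^3}$.
\end{enumerate}
In particular, one extension of $K$, of degree bounded in terms of $d$, $h$ and $e$ alone, makes every such $\rho$ diagonalizable. Every potentially crystalline representation of $G_K$ is potentially diagonalizable.
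\end{thm}

\begin{proof}
We may assume that $\rho$ is defined over $E$. After a twist by a crystalline character, all $a_\tau$ are zero. By Proposition \ref{normal}, $\rho|_{G_{K_1}}\simeq V(A)$ with $A$ in normal form. The field $K_1$ has ramification index $em$.

If $p\geq(3h+2)em$, then $p\nmid em$ and $(\pi^{1/m})^{em}\in K_0$, so \S\ref{tamesec} applies to $K_1$. For regular weights $p$ is good by Lemma \ref{good}, and Proposition \ref{tame} gives (1).

For fixed $d,h,e$, there are only finitely many data $((\mu_j)_{1\leq j\leq em},\nu)$ as in \S\ref{tamesec}, and they do not involve $p$ or $k$. Take $p_0\geq(3h+2)em$ larger than every prime which fails to be good for one of them. Then Proposition \ref{tame} gives (2).

For (3), apply Proposition \ref{wild} over $K_1$. The extension there has degree $p^{240dh^3\ell}$, and $p^\ell\leq p^2emh$.

Using (2) for $p\geq p_0$ and (3) for $p<p_0$, we get an extension of $K$ of degree at most $\lcm(1,\ldots,d)\cdot m\cdot(p_0^2emh)^{240dh^3}$. For the last assertion, first pass to a field over which the representation is crystalline.
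\end{proof}

For $d=e=2$, the ramification index $m$ in (1) cannot be lowered.

\begin{prop}\label{sharp}
Let $m=\lcm(1,\ldots,h)$, $p\geq2(3h+2)m$ and $K=\Q_p(\sqrt p)$. Suppose that every two-dimensional crystalline representation of $G_K$ with regular weights in $\{0,\ldots,h\}$ is diagonalizable over $L$. Then $L/K$ has ramification index at least $m$.
\end{prop}

\begin{proof}
Fix $1\leq g\leq h$. In \S\ref{tamesec} take $e=2$, $\mu_1=\mu_2=(0,g)$ and $\nu=(1,2g-1)$. The polynomial $F=\int_0^u(z^2-1)^{g-1}dz$ is $p$-integral, of degree $2g-1$, with unit leading coefficient. It is constant to order $g$ at $u=\pm1$. So
$$\{(y_1,y_2):y_2\equiv Fy_1\bmod(u^2-1)^g\}$$
equals $M(x)$ for some $x\in\Fl(\bigO)$. Since $F,1,u,\ldots,u^{2g-2}$ form a basis of $\bigO[u]/(u^2-1)^g$, we have $x\in\W(\bigO)$.

The Kisin matrix $B=\sqrt p\cdot C(x)$ has constant frames, and it reduces to $u^\nu$. Apply Proposition \ref{family} with $\eta=Y_B^{-1}-1$ and $H=1$, as in Proposition \ref{tame}. We get a crystalline representation with weights $\{0,g\}$ at both embeddings, whose Kisin matrix still reduces to $u^\nu$. On inertia, its semisimplified reduction is $\omega\oplus\omega^{2g-1}$, where $\omega$ is the fundamental character of $K$ of level one.

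Let $e'$ be the ramification index of $L/K$, and let $\omega_\sigma$ be the fundamental characters of $L$ attached to the embeddings of its residue field. On the inertia group of $L$ we have $\omega=\prod_\sigma\omega_\sigma^{e'}$. A crystalline character of $G_L$ with weights in $\{0,g\}$ reduces there to $\prod_\sigma\omega_\sigma^{gb_\sigma}$, with $0\leq b_\sigma\leq2e'$. By hypothesis $\omega$ has this form.

If $e'<m$, then all these exponents are less than $p-1$, so $e'=gb_\sigma$. This holds for every $g\leq h$. Hence $m$ divides $e'$, a contradiction.
\end{proof}

\begin{rem}
Two questions remain open. We have not made $p_0$ explicit for irregular weights. We also do not know whether the wild extension in Theorem \ref{main} (3) can always be replaced by a tame one. For small $p$, both the estimate on $Y_B$ in Proposition \ref{tame} and the count in Lemma \ref{good} break down.
\end{rem}

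\end{document}
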